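\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\MY}{MY}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\IC}{\mathbf{C}^{-1}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}
\title[Miyaoka-Yau type inequalities and hyperbolicity]
{Approximate vanishing, Miyaoka-Yau type inequalities and the
Green-Griffiths-Lang conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the discriminant of a semistable system of Hodge bundles
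controls all its higher Chern characters, and also its instability on
every curve outside a proper closed subset. The estimates are uniform
in the underlying variety. They have two consequences for a projective
$n$-fold $X$ with ample canonical class. Every Chern number of $X$
differs from its ball quotient value by at most a dimensional constant
times the defect in the Miyaoka-Yau inequality. If this defect is less
than $\varepsilon_nK_X^n$, where $\varepsilon_n>0$ depends only on
$n$, then $X$ has big cotangent bundle and satisfies the strong
Green-Griffiths-Lang conjecture.
\end{abstract}

\maketitle

\section{Introduction}
Let $(X,H)$ be a polarized smooth complex projective variety of
dimension $n\geq2$. The discriminant of a vector bundle $E$ of rank
$r$ on $X$ is $\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2$. The
Bogomolov-Gieseker inequality $H^{n-2}\Delta(E)\geq0$ holds for
semistable bundles and, by Simpson's work, for semistable Higgs
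bundles. The case of equality is very rigid:

\begin{theorem}[\cite{Si2, BH}]\label{flat}
Let $E$ be a $\mu_H$-semistable Higgs bundle such that
$H^{n-2}\Delta(E)=0$. Then $\ch(E)$ is numerically equivalent to
$re^{c_1(E)/r}$, and the pull-back of $E$ to any smooth projective
curve is a semistable Higgs bundle.
\end{theorem}

If $K_X$ is ample, the inequality for the Higgs bundle
$\Omega_X\oplus\cO_X$ is the Miyaoka-Yau inequality
$$\MY(X):=\big(2(n+1)c_2(X)-nc_1(X)^2\big)K_X^{n-2}\geq0.$$
Equality characterizes ball quotients \cite{Yau, Si1}. These are
hyperbolic, and their Chern numbers are fixed multiples of $K_X^n$.

The discriminant is still informative when it is positive. Using
tilt-stability, Sun \cite{Sun} obtained from it an effective vanishing
theorem for $H^{n-1}$ of a stable sheaf, and a bound for $\ch_3$ of a
stable sheaf on $\mathbb{P}^3$. A corrected form of the inequality for
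$\ch_3$ conjectured in \cite{BMT} has now been proved on all smooth
projective varieties by Li, Liu, Perry and Zhao \cite{LLPZ}. It
involves a constant depending on $(X,H)$, and it does not concern
Higgs bundles. For the geography of varieties one needs both a Higgs
field and uniformity in $X$.

\begin{question}
What survives of Theorem \ref{flat}, uniformly in $X$, when
$H^{n-2}\Delta(E)$ is positive but small compared with $H^n$?
\end{question}

We give an answer for systems of Hodge bundles (Definition
\ref{def}). For an integer $a\geq1$, call $(X,H,E)$
\emph{$a$-bounded} if $H$ is very ample and $aH-K_X$, $E(aH)$ and
$E^*(aH)$ are nef. No bound on $H^n$ is imposed. Put
$$B=\frac{c_1(E)}{r},\qquad \ch^B(E)=e^{-B}\ch(E),\qquad
\delta(E)=\frac{H^{n-2}\Delta(E)}{H^n}.$$
Both conclusions of Theorem \ref{flat} have quantitative forms.

\begin{theorem}\label{main1}
Suppose that $E$ is a $\mu_H$-semistable system of Hodge bundles of
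rank $r$, and that $(X,H,E)$ is $a$-bounded. Let $l\geq1$ and
$k_1,\dots,k_l\geq2$, with $k=k_1+\dots+k_l\leq n$. Then
$$\big|H^{n-k}\ch^B_{k_1}(E)\cdots\ch^B_{k_l}(E)\big|\leq
\kappa\,a^{k-2}H^{n-2}\Delta(E),$$
where $\kappa$ depends only on $n$ and $r$.
\end{theorem}

\begin{theorem}\label{main2}
There is a constant $\kappa$, depending only on $n$ and $r$, with the
following property. Let $E$ be as in Theorem \ref{main1}, and let
$t>\kappa\big(a^{n-2}\delta(E)\big)^{1/n}$. Then there is a proper
Zariski closed subset $Z\subset X$ such that
$$\frac{\deg Q}{\rank Q}\geq\deg\nu^*(B-tH)$$
for every nonconstant morphism $\nu:C\to X$ from a smooth projective
curve with $\nu(C)\not\subset Z$, and every nonzero Higgs quotient
bundle $Q$ of $\nu^*E$.
\end{theorem}

The proofs go through characteristic $p$. The inverse Cartier
transform turns $E$ into a vector bundle $V$ whose $k$-th Chern
character is multiplied by $p^k$, while its instability stays bounded
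as $p$ grows. The intermediate cohomology of the twists of $V$ need
not vanish, but we show that it has dimension at most
$\kappa a^{n-2}H^{n-2}\Delta(E)p^n$, up to lower order terms. This
approximate vanishing theorem gives Theorem \ref{main1}. It also shows
that a small twist of $V$ is generically generated by its sections.
Differentiating these sections with the connection, we find that their
determinant has multiplicity of order $p$ along each curve which
violates Theorem \ref{main2}. This puts all such curves on one
hypersurface.

The use of the inverse Cartier transform for inequalities, positivity
and vanishing goes back to Langer \cite{La2, La3} and Arapura
\cite{Ara2}. Letting $p$ tend to infinity in order to remove error
terms is a classical device, which is also central in \cite{LLPZ}.

\subsection*{Applications to Chern numbers}
If $K_X$ is ample, then $(X,H,\Omega_X\oplus\cO_X)$ is
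$(n+1)$-bounded for a multiple $H$ of $K_X$ depending only on $n$. For
a partition $I=(i_1,\dots,i_l)$ of $n$, write
$$c_I=c_{i_1}\cdots c_{i_l},\qquad
b_I=\frac{1}{(n+1)^n}\binom{n+1}{i_1}\cdots\binom{n+1}{i_l}.$$
A ball quotient satisfies $c_I(\Omega_X)=b_IK_X^n$.

\begin{theorem}\label{Chern}
There is a constant $\kappa_n$ such that
$$\big|c_I(\Omega_X)-b_IK_X^n\big|\leq\kappa_n\MY(X)$$
for every smooth projective $n$-fold $X$ with $K_X$ ample, and every
partition $I$ of $n$.
\end{theorem}

Hunt \cite{Hunt} (for $n=3$) and Du and Sun \cite{DS} proved that the
Chern ratios of these varieties lie in a bounded region. Theorem
\ref{Chern} places that region in a pointed cone whose vertex is the
ball quotient point. The linear dependence on $\MY(X)$ is optimal
(Remark \ref{sharp}).

\subsection*{Applications to hyperbolicity}
The strong Green-Griffiths-Lang conjecture \cite{GG, Lang} predicts
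that a variety of general type has a proper closed subset containing
all entire curves and all positive-dimensional subvarieties which are
not of general type. We prove it near the Miyaoka-Yau bound.

\begin{theorem}\label{GGL}
For each $n\geq2$ there is $\varepsilon_n>0$ with the following
property. Let $X$ be a smooth projective $n$-fold with $K_X$ ample and
$$\big(2(n+1)c_2(X)-nc_1(X)^2\big)K_X^{n-2}<\varepsilon_nK_X^n.$$
Then $\Omega_X$ is big, and there is a proper Zariski closed subset
$Z\subset X$ such that:
\begin{enumerate}
\item every subvariety of $X$ not contained in $Z$ is of general type;
\item every nonconstant holomorphic map $\mathbb{C}\to X$ has image in
$Z$.
\end{enumerate}
\end{theorem}

Theorem \ref{precise} is a more precise statement, whose constants
tend to those of the ball as $\MY(X)/K_X^n\to0$.

For minimal surfaces of general type, results of this kind are
classical. Bogomolov \cite{Bog} showed that $\Omega_X$ is big when
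$c_1^2>c_2$. For $c_1^2>2c_2$, Miyaoka \cite{Miy} proved that
$\Omega_X$ is almost everywhere ample, and Lu and Yau \cite{LY} proved
the degeneracy of entire curves. McQuillan \cite{McQ} extended the
latter result to $c_1^2>c_2$. These arguments start from the
Riemann-Roch formula, which on a surface yields sections as soon as
$H^2$ is controlled. For $n\geq3$ the intermediate cohomology
interferes. Demailly \cite{Dem2} produced jet differentials on all
varieties of general type, but their base locus is not understood.
The conjecture is known for special classes, such as compactified
locally symmetric varieties of high level (see \cite{Nad}). We know of
no earlier criterion for it in dimension $n\geq3$ by a strict
inequality between Chern numbers. Theorem \ref{GGL} assumes nothing
about the fundamental group; already for $n=2$, the ratio
$c_1^2/c_2$ can approach $3$ among simply connected surfaces
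\cite{RU}.

All our constants are effectively computable, but we have not
optimized them. For $n=2$, Theorem \ref{GGL} is weaker than the
results just quoted. It says nothing about varieties far from the
Miyaoka-Yau bound.

\subsection*{Organization of the paper}
Section \ref{S2} collects the facts we need on Higgs bundles and
reduction modulo $p$. The approximate vanishing theorem is proved in
Section \ref{S3}. Sections \ref{S4} and \ref{S5} contain the proofs of
Theorems \ref{main1} and \ref{main2}. In Section \ref{S6} we apply
them to canonically polarized varieties.

\subsection*{Notation}
We write $G(j)=G\otimes\cO(jH)$ and $x_+=\max\{x,0\}$. The absolute
Frobenius morphism is denoted by $F$. Projective bundles parametrize
quotients, and a bundle $G$ is big if $\cO_{\mathbb{P}(G)}(1)$ is big.
The letter $\kappa$ stands for a positive constant which depends only
on $n$ and $r$, and may change from line to line. The constant in a
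symbol $O(\cdot)$ may depend on all the complex data, but not on the
prime $p$.

\section{Preliminaries}\label{S2}
In this section $Y$ is a smooth projective variety of dimension $m$
over an algebraically closed field $\mathbf{k}$, and $H$ is a very
ample divisor on $Y$.

\subsection{Stability for Higgs bundles}
The slope of a nonzero torsion free sheaf $G$ is
$$\mu_H(G)=\frac{H^{m-1}c_1(G)}{H^m\rank G}.$$
We denote by $w(G)$ the difference between the largest and the
smallest slope in its Harder-Narasimhan filtration. This number always
refers to the underlying sheaf, even if $G$ carries more structure.

\begin{definition}\label{def}
A \emph{Higgs sheaf} is a coherent sheaf $E$ with an $\cO_Y$-linear
map $\theta:E\to E\otimes\Omega_Y$ such that $\theta\wedge\theta=0$. A
Higgs bundle is \emph{$\mu_H$-semistable} if $\mu_H(G)\leq\mu_H(E)$
for all nonzero $\theta$-invariant subsheaves $G$. It is a
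\emph{system of Hodge bundles} if $E=\bigoplus_iE^i$ with
$\theta(E^i)\subset E^{i-1}\otimes\Omega_Y$.
\end{definition}

For a morphism $\nu:C\to Y$ from a smooth curve, the Higgs field of
$\nu^*E$ is obtained by composing with $\nu^*\Omega_Y\to\Omega_C$.

\begin{theorem}[Simpson]\label{Simpson}
Let $E$ and $E'$ be $\mu_H$-semistable Higgs bundles over
$\mathbb{C}$, with $m\geq2$. Then $H^{m-2}\Delta(E)\geq0$, and
$E\otimes E'$ is $\mu_H$-semistable.
\end{theorem}
\begin{proof}
See \cite{Si1, La2} for the first assertion and
\cite[Corollary 3.8]{Si2} for the second.
\end{proof}

\subsection{The inverse Cartier transform}
Assume now that $\mathbf{k}$ has characteristic $p$. We call a Higgs
field, or the $p$-curvature of an integrable connection,
\emph{nilpotent} if every product of $p-1$ of its components is zero.

\begin{theorem}[Ogus, Vologodsky]\label{OV}
A lifting of $Y$ to $W_2(\mathbf{k})$ determines an exact equivalence
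$\IC$ from nilpotent Higgs sheaves to coherent sheaves with an
integrable connection of nilpotent $p$-curvature. Moreover:
\begin{enumerate}
\item if $\theta=0$, then $\IC(E)=F^*E$;
\item if $\nu:C\to Y$ is a morphism from a smooth curve which lifts to
$W_2(\mathbf{k})$, and $E$ is locally free, then
$\nu^*\IC(E)\cong\IC(\nu^*E)$.
\end{enumerate}
\end{theorem}
\begin{proof}
See \cite{OV} and \cite{LSZ}. In the description of \cite{LSZ},
$\IC(E)$ is obtained by regluing $F^*E$ with the maps
$\exp(h(F^*\theta))$, where $h$ is the difference of two local
liftings of Frobenius. The isomorphism in (2) is given locally by the
same formula, with $h$ the difference of the two liftings of
$F\circ\nu=\nu\circ F$; see also \cite{La3}.
\end{proof}

A nilpotent Higgs sheaf has a filtration whose quotients have zero
Higgs field. Hence $\IC(E)$ and $F^*E$ have the same class in the
Grothendieck group.

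\begin{lemma}\label{width}
Suppose that $T_Y(e)$ is globally generated, where $e\geq0$. If $E$ is
a $\mu_H$-semistable nilpotent Higgs bundle of rank $r$, then
$w(\IC(E))\leq(r-1)e$.
\end{lemma}
\begin{proof}
Write $\IC(E)=(W,\nabla)$. By Theorem \ref{OV}, a nonzero
$\nabla$-invariant subsheaf of $W$ is $\IC(G)$ for a Higgs subsheaf
$G\subset E$, so its slope is $p\mu_H(G)\leq\mu_H(W)$. Therefore no
proper nonzero term $W'$ of the Harder-Narasimhan filtration is
invariant, and $\nabla$ induces a nonzero linear map
$W'\to(W/W')\otimes\Omega_Y$. As $\Omega_Y$ is a subbundle of a sum of
copies of $\cO_Y(e)$, consecutive slopes of the filtration differ by
at most $e$.
\end{proof}

We also use Langer's restriction theorem.

\begin{theorem}[Langer]\label{Langer}
Suppose that $m\geq2$ and that $T_Y(e)$ is globally generated, where
$e\geq0$. Let $G$ be a vector bundle of rank $r$ with
$H^{m-2}\Delta(G)\geq0$. Then for a general $D\in|H|$,
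$$w(G|_D)^2\leq\frac{H^{m-2}\Delta(G)}{H^m}
+r^2\big(w(G)+2(r-1)e\big)^2.$$
\end{theorem}
\begin{proof}
This follows from \cite[Theorem 3.1]{La1}, after bounding the
invariants $L_{\max}(G)$ and $L_{\min}(G)$ which occur there by
\cite[Corollary 2.5]{La1}.
\end{proof}

\subsection{Reduction modulo $p$}\label{red}
Finitely many complex varieties, bundles, morphisms and points can be
defined over a subring $A\subset\mathbb{C}$ which is smooth over
$\mathbb{Z}$. After inverting an element of $A$, any finite list of
the following properties holds on all geometric fibers: smoothness,
finiteness, ampleness, very ampleness, global generation, exactness of
a sequence of bundles, and semistability of a Higgs bundle. The last
one is proved as in \cite[Proposition 2.3.1]{HL}, invariance under
$\theta$ being a closed condition on the Quot scheme.

For each large prime $p$ we choose a homomorphism
$A\to\mathbf{k}=\overline{\mathbb{F}}_p$. By smoothness it lifts to
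$W_2(\mathbf{k})$, so all the data reduce to $\mathbf{k}$ together
with compatible liftings. Intersection numbers are unchanged. We
denote the reductions by the same letters as the original objects.

\section{An approximate vanishing theorem}\label{S3}
In Sections \ref{S3}--\ref{S5} we fix $(X,H,E)$ and $a$ as in Theorem
\ref{main1}, and write $d=H^n$ and $\delta=\delta(E)\geq0$.

Let $\mathcal{A}$ be the sheaf of triples consisting of a vector field
on $X$ and of derivations of $\det E$ and $\cO_X(1)$ lying over it. It
is an extension of $T_X$ by $\cO_X^{\oplus2}$. Fix an integer $e\geq1$
such that $\mathcal{A}(e)$ and $\cO_X(-K_X)(e-n)$ are globally
generated.

Reduce modulo a large prime $p$, and put
$$V=\IC(E)\otimes(\det E)^{-\lfloor p/r\rfloor}.$$
Then $\mu_H(V)=O(1)$, and numerically
\begin{equation}\label{chV}
\Delta(V)=p^2\Delta(E),\qquad \ch_k(V)=p^k\ch^B_k(E)+O(p^{k-1}).
\end{equation}
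Let $X=X_n\supset X_{n-1}\supset\dots\supset X_1$ be successive
general hyperplane sections over $\mathbf{k}$, with $\dim X_k=k$. We
first locate the cohomology of $V$, using a resolution argument from
\cite{Ara1}.

\begin{lemma}\label{range}
There is a positive integer $b\leq\kappa ap$ such that, for
$1\leq k\leq n$, the group $H^q(X_k,V(j))$ vanishes if $q>0$ and
$j\geq b$, or if $q<k$ and $j\leq-b$.
\end{lemma}
\begin{proof}
We start over $\mathbb{C}$. Let $G$ be one of $E^i$, $(E^i)^*$,
$\cO_X$. Then $G(a)$ and $G^*(a)$ are nef. Griffiths' vanishing
theorem \cite[Section 7.3.A]{Laz} says that
$\omega_X\otimes G(a)\otimes\det(G(a))\otimes L$ has no higher
cohomology when $L$ is ample. It follows that $G(j)$ has no higher
cohomology for $j>(2r+2)a$. Thus $G$ is $m$-regular, where
$m=(2r+2)a+n+1$.

Since $\cO_X$ is $m$-regular, for any $m'$-regular bundle $G'$ the
kernel of the surjection $H^0(G'(m'))\otimes\cO_X(-m')\to G'$ is
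$(m'+m)$-regular. So there is an exact sequence
$$P_n\to\dots\to P_1\to G\to0,$$
where $P_i$ is a sum of copies of $\cO_X(-im)$. We include these
sequences, and the ampleness of $(a+1)H-K_X$ and
$r(a+1)H\pm c_1(E)$, among the data to be reduced.

The sequences stay exact after applying $F^*$. Kodaira vanishing holds
on the reduction of $X$ by \cite{DI}. Hence, if $j\geq p(nm+2a+2)$,
the bundles $F^*P_i\otimes(\det E)^{\pm\lfloor p/r\rfloor}(j)$ and
their twists by $\omega_X$ have no higher cohomology. The same is then
true with $G$ in place of $P_i$. Now $\IC(E)$ is an iterated extension
of the bundles $F^*E^i$. So $V(j)$ and $\omega_X\otimes V^*(j)$ have
no higher cohomology for these $j$, which by Serre duality is the case
$k=n$. The restriction sequences give all cases with
$b=p(nm+2a+2)+n$.
\end{proof}

Let $\mu_1,\dots,\mu_r$ be the Harder-Narasimhan slopes of
$V|_{X_1}$ with respect to $H$, repeated according to rank, and put
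$\lambda=\max_i|\mu_i|$.

\begin{lemma}\label{lambda}
We have $\lambda\leq\kappa\sqrt{\delta}\,p+O(1)$ and
$\lambda\leq\kappa ap+O(1)$.
\end{lemma}
\begin{proof}
The bundle $\Omega^{k-1}_{X_k}(k)\cong T_{X_k}(K_X+nH)$ is globally
generated, because $\Omega^{k-1}_{\mathbb{P}^N}(k)$ is. Hence
$T_{X_k}(e)$ is globally generated. Lemma \ref{width} gives
$w(V)=O(1)$. By Theorem \ref{Langer} and (\ref{chV}),
$$w(V|_{X_{k-1}})\leq\sqrt{\delta}\,p+r\,w(V|_{X_k})+O(1).$$
As $\sum\mu_i=O(1)$, the first bound follows. The second follows from
the vanishing of $H^0(X_1,V(-b))$ and $H^1(X_1,V(b))$, by Riemann-Roch
for the first and the last Harder-Narasimhan factor.
\end{proof}

\begin{lemma}\label{sections}
Let $G$ be a sheaf on $X_k$ whose restrictions to $X_k,\dots,X_1$ are
torsion free, and let $\sigma_1,\dots,\sigma_g$ be the
Harder-Narasimhan slopes of $G|_{X_1}$, repeated according to rank.
Then
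$$h^0(X_k,G(j))\leq\frac{d}{k!}\sum_{i=1}^g(\sigma_i+j+k)_+^k.$$
\end{lemma}
\begin{proof}
A semistable bundle on a curve has no sections if its degree is
negative, and at most $\deg+\rank$ independent sections otherwise.
This is the case $k=1$. For the inductive step, use
$h^0(X_k,G(j))\leq\sum_{u\leq j}h^0(X_{k-1},G(u))$ and
$\sum_{u\leq j}(y+u)_+^{k-1}\leq(y+j+1)_+^k/k$.
\end{proof}

Applying the lemma to $V$ and to $\omega_{X_k}\otimes V^*$, we obtain
a constant $\rho\geq0$, independent of $p$, such that
\begin{equation}\label{ends}
\begin{aligned}
h^0(X_k,V(j))&\leq\frac{d}{k!}\sum_{i=1}^r(\mu_i+j+\rho)_+^k,\\
h^k(X_k,V(j))&\leq\frac{d}{k!}\sum_{i=1}^r(-\mu_i-j+\rho)_+^k.
\end{aligned}
\end{equation}

\begin{theorem}\label{van}
For $0<q<k\leq n$ we have, uniformly in $j\in\mathbb{Z}$,
$$h^q(X_k,V(j))\leq\kappa\,a^{k-2}d\,\delta\,p^k+O(p^{k-1}).$$
\end{theorem}
\begin{proof}
By Lemma \ref{range} we may assume $|j|<b$. Consider first $k=2$. For
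real $x$ one has
$(x+\rho)_+^2+(-x+\rho)_+^2\leq x^2+2\rho|x|+2\rho^2$. Since
$\sum\mu_i=O(1)$ and $\lambda=O(p)$, (\ref{ends}) gives
$$h^0(X_2,V(j))+h^2(X_2,V(j))\leq
\frac d2\Big(rj^2+\sum_i\mu_i^2\Big)+O(p).$$
By (\ref{chV}) and $\ch_2^B(E)=-\Delta(E)/2r$,
$$\chi(X_2,V(j))=\frac d2\Big(rj^2-\frac{\delta p^2}{r}\Big)+O(p).$$
The terms $rj^2$ cancel on subtracting, and Lemma \ref{lambda} yields
$$h^1(X_2,V(j))\leq\frac d2\Big(r\lambda^2+\frac{\delta p^2}{r}\Big)
+O(p)\leq\kappa d\delta p^2+O(p).$$

Let now $k\geq3$. The restriction sequences and Lemma \ref{range} give
\begin{align*}
h^q(X_k,V(j))&\leq\sum_{-b<u\leq j}h^q(X_{k-1},V(u))
&&\text{if }q\leq k-2,\\
h^{q}(X_k,V(j))&\leq\sum_{j<u\leq b}h^{q-1}(X_{k-1},V(u))
&&\text{if }q=k-1.
\end{align*}
Each sum has at most $2b\leq\kappa ap$ terms, and involves only
intermediate cohomology of $X_{k-1}$. The theorem follows by induction
on $k$.
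\end{proof}

\section{Bogomolov-Gieseker type inequalities}\label{S4}
We begin with a single Chern character.

\begin{proposition}\label{single}
For $2\leq k\leq n$ we have
$|H^{n-k}\ch_k^B(E)|\leq\kappa a^{k-2}d\delta$.
\end{proposition}
\begin{proof}
By (\ref{chV}) and Riemann-Roch,
$\chi(X_k,V)=p^kH^{n-k}\ch^B_k(E)+O(p^{k-1})$. The two bounds of Lemma
\ref{lambda} give
$$\lambda^k=\lambda^2\lambda^{k-2}\leq
\kappa a^{k-2}\delta p^k+O(p^{k-1}).$$
By (\ref{ends}), the estimate of Theorem \ref{van} for $j=0$ is
therefore valid for $q=0$ and $q=k$ as well. Sum over $q$, divide by
$p^k$, and let $p\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $x_1,\dots,x_r$ be the Chern roots of $E$ minus $B$, so that
$\sum x_j=0$. For $\mathbf{m}\in\mathbb{Z}_{\geq0}^r$ put
$$E_{\mathbf{m}}=\bigotimes_{i=1}^r
\Big(\bigwedge\nolimits^iE\Big)^{\otimes m_i}.$$
This is a direct summand of a tensor power of $E$. By Theorem
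\ref{Simpson} it is a semistable system of Hodge bundles. The triple
$(X,H,E_{\mathbf{m}})$ is $a'$-bounded for
$a'=a\max\{1,\sum im_i\}$. The Chern character of $E_{\mathbf{m}}$,
twisted by its own class $c_1/\rank$, is
$$\Phi_{\mathbf{m}}=\prod_{i=1}^rs_i(e^{x_1},\dots,e^{x_r})^{m_i},$$
where $s_i$ is the $i$-th elementary symmetric function. The quadratic
part of $\Phi_{\mathbf{m}}$ is a multiple of $\sum x_j^2$. So
$\Delta(E_{\mathbf{m}})$ is a multiple of $\Delta(E)$, by a factor
depending only on $r$ and $\mathbf{m}$.

The expression $\prod_{i=1}^l\sum_{j=1}^r(e^{x_j}-1)^{k_i}$ is a
symmetric polynomial in the $e^{x_j}$. It is thus a finite linear
combination of the $\Phi_{\mathbf{m}}$, with coefficients depending
only on $r$ and the $k_i$. Its part of degree $k$ is
$\prod_ik_i!\,\ch^B_{k_i}(E)$. It remains to apply Proposition
\ref{single} to each $E_{\mathbf{m}}$ which occurs.
\end{proof}

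\section{Restriction to curves}\label{S5}
The proof of Theorem \ref{main2} has three steps. We produce sections
of $V$, show that their determinant is very singular along
destabilizing curves, and pass to a hypersurface of bounded degree.

\begin{proposition}\label{gen}
There is $\kappa_0>0$, depending only on $n$ and $r$, with the
following property. If $0<s\leq a$ and
$s^n\geq\kappa_0a^{n-2}\delta$, then for all large $p$ the global
sections of $V(\lfloor sp\rfloor)$ generate it at the generic point of
$X$.
\end{proposition}
\begin{proof}
Put $j=\lfloor sp\rfloor$. Fix $\eta\in(0,1)$, depending only on $n$
and $r$, such that $(r-1)(1+\eta)^n<r-\eta$. The hypotheses give
$s^2\geq\kappa_0\delta$. If $\kappa_0$ is large, Lemma \ref{lambda}
therefore gives $\lambda\leq\eta sp+O(1)$, and (\ref{ends}) gives
$H^n(X,V(j))=0$ for large $p$. By Riemann-Roch and Proposition
\ref{single},
$$\chi(X,V(j))\geq\Big(\frac{rs^n}{n!}-\kappa a^{n-2}\delta\Big)dp^n
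+O(p^{n-1}).$$
Together with Theorem \ref{van} this shows, again for $\kappa_0$
large, that
\begin{equation}\label{lower}
h^0(X,V(j))\geq(r-\eta)\frac{d(sp)^n}{n!}+O(p^{n-1}).
\end{equation}

Suppose that all these sections lie in $G(j)$, where $G\subset V$ is a
saturated subsheaf of rank at most $r-1$. The $X_k$ are general, so we
may assume that $G|_{X_k}$ is a subsheaf of $V|_{X_k}$ for each $k$.
The slopes of $G|_{X_1}$ are then at most $\lambda$, and Lemma
\ref{sections} gives
$$h^0(X,G(j))\leq(r-1)(1+\eta)^n\frac{d(sp)^n}{n!}+O(p^{n-1}).$$
For large $p$ this contradicts (\ref{lower}).
\end{proof}

\begin{lemma}\label{mult}
Let $x\in X(\mathbf{k})$, let $\varphi_0$ be a nonzero linear form on
the fiber of $V$ at $x$, and let $N$ be an integer. Suppose that
$\varphi_0$ annihilates the value at $x$ of every global section of
$V(j)$, for all $j\leq N$. If $0\leq i<p$ and $j+ie\leq N$, then the
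determinant of any $r$ global sections of $V(j)$ vanishes at $x$ to
order at least $i+1$.
\end{lemma}
\begin{proof}
Trivialize $\det E$ and $\cO_X(1)$ near $x$. This identifies each
$V(j)$ locally with $\IC(E)$, which has an integrable connection
$\nabla$. Choose local coordinates $z_1,\dots,z_n$ at $x$, extend
$\varphi_0$ to a local section of $V^*$, and set
$$\varphi=\sum_{|\alpha|\leq p-1}\frac{(-z)^\alpha}{\alpha!}
\nabla^\alpha\varphi_0,$$
where $\nabla^\alpha$ denotes iterated covariant differentiation along
the coordinate vector fields. Then $\varphi(x)=\varphi_0(x)$, and
$\nabla\varphi$ has coefficients in $\fm_x^{p-1}$.

We claim that $\varphi(v)\in\fm_x^{i+1}$ for all $v\in H^0(X,V(j))$,
whenever $i<p$ and $j+ie\leq N$. This implies the lemma, since
$\varphi$ is part of a local frame of $V^*$. For $i=0$ the claim is
the hypothesis. Let $i\geq1$. By the Leibniz rule, a global section of
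$\mathcal{A}(e)$ defines a differential operator
$\partial:V(j)\to V(j+e)$ on all of $X$. Near $x$ it has the form
$\partial v=\nabla_\xi v+uv$, where $\xi$ is a vector field and $u$ is
a function. By induction, both $\varphi(v)$ and $\varphi(\partial v)$
lie in $\fm_x^i$. Hence
$$\xi(\varphi(v))=\varphi(\partial v)-u\varphi(v)
+(\nabla_\xi\varphi)(v)\in\fm_x^i.$$
The fields $\xi$ obtained in this way generate $T_X$ near $x$. So the
homogeneous part of degree $i$ of $\varphi(v)$ has vanishing partial
derivatives. As $0<i<p$, it is zero by Euler's formula.
\end{proof}

The next lemma is a standard consequence of an argument of Hochster
and Huneke \cite{HH}.

\begin{lemma}\label{points}
Let $\Sigma\subset\mathbb{P}^n(\mathbf{k})$ be finite. If a nonzero
form $g$ of degree $N$ vanishes to order at least $i\geq1$ at each
point of $\Sigma$, then $\Sigma$ lies on a hypersurface of degree at
most $nN/i$.
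\end{lemma}
\begin{proof}
Let $J$ be the homogeneous ideal of $\Sigma$, and let $q$ be a power
of $p$. By flatness of Frobenius, $J$ and its Frobenius power
$J^{[q]}$ have the same associated primes. At each of them $J$ is
generated by $n$ elements, so there $J^{nq}\subset J^{[q]}$. Hence
$g^{\lceil nq/i\rceil}\in J^{[q]}$, and $J$ contains a nonzero form of
degree at most $N\lceil nq/i\rceil/q$. Let $q\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Since $E(a)$ and $aH-B$ are nef, the assertion holds with
$Z=\emptyset$ if $t\geq2a$. Assume therefore that
$2(\kappa_0a^{n-2}\delta)^{1/n}<t<2a$, so that Proposition \ref{gen}
applies to $s=t/2$.

Call $x\in X(\mathbb{C})$ \emph{bad} if it lies on the image of a
nonconstant map $\nu:C\to X$ for which the asserted inequality fails.
Fix a finite morphism $f:X\to\mathbb{P}^n$ with
$f^*\cO(1)=\cO_X(1)$. Put $\sigma=\min\{t/2e,\,1/2\}$, and fix an
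integer $M\geq nrtd/\sigma$. We shall show that the image under $f$ of
any finite set of bad points lies on a hypersurface of degree $M$. The
space of forms of degree $M$ is finite dimensional, so one such
hypersurface will then contain the images of all bad points. Its
preimage is the required set $Z$.

\medskip
\noindent{\bf Step 1.} {\em Reduction of finitely many bad points.}

Suppose that $x_1,\dots,x_l$ are bad, and that no nonzero form of
degree $M$ vanishes at all the $f(x_u)$. For each $u$ choose a curve
$\nu_u:C_u\to X$, a point of $C_u$ over $x_u$, and a Higgs quotient
bundle $Q_u$ of $\nu_u^*E$ with
\begin{equation}\label{bad}
\frac{\deg Q_u}{\rank Q_u}<\deg\nu_u^*(B-tH).
\end{equation}
Replacing $Q_u$ by its last Harder-Narasimhan factor as a Higgs
bundle, we may assume that it is semistable. Add all these objects to
the data of Section \ref{red}. After inverting a nonzero maximal minor
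of the evaluation matrix, we may assume that the reductions of the
$f(x_u)$ lie on no hypersurface of degree $M$.

\medskip
\noindent{\bf Step 2.} {\em Sections degenerate at the bad points.}

By Theorem \ref{OV}, the bundle
$$W_u=\IC(Q_u)\otimes\nu_u^*(\det E)^{-\lfloor p/r\rfloor}$$
is a quotient of $\nu_u^*V$. By Lemma \ref{width} on $C_u$, each
Harder-Narasimhan factor of $W_u$ has degree to rank ratio
$$p\Big(\frac{\deg Q_u}{\rank Q_u}-\deg\nu_u^*B\Big)+O(1).$$
In view of (\ref{bad}), for large $p$ we get
$H^0(C_u,W_u\otimes\nu_u^*\cO_X(j))=0$ for all $j\leq tp$. Thus the
hypothesis of Lemma \ref{mult} holds at $x_u$ with
$N=\lfloor tp\rfloor$, for any nonzero linear form which factors
through the fiber of $W_u$.

\medskip
\noindent{\bf Step 3.} {\em A hypersurface of degree $M$.}

Let $j=\lfloor tp/2\rfloor$. By Proposition \ref{gen}, some $r$
sections of $V(j)$ have nonzero determinant. Let $D$ be its divisor.
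For large $p$,
$$H^{n-1}D=rjd+O(1)\leq rtdp.$$
Lemma \ref{mult}, with $i=\lfloor\sigma p\rfloor$, shows that $D$ has
multiplicity at least $\sigma p$ at every $x_u$. The divisor $f_*D$
has degree $H^{n-1}D$. Its multiplicity at $f(x_u)$ is at least that
of $D$ at $x_u$, by the projection formula for a general line through
$f(x_u)$. By Lemma \ref{points}, the points $f(x_u)$ lie on a
hypersurface of degree at most $nrtd/\sigma\leq M$. This contradicts
Step 1.
\end{proof}

\section{Varieties with ample canonical class}\label{S6}
Let $X$ be a smooth complex projective $n$-fold with $K_X$ ample. Let
$E=\Omega_X\oplus\cO_X$, with the Higgs field which is the identity
$\Omega_X\to\cO_X\otimes\Omega_X$ on the first summand and zero on the
second. Then $r=n+1$, $B=K_X/(n+1)$ and
$K_X^{n-2}\Delta(E)=\MY(X)$. By \cite{Dem1}, there is an integer
$m_n$, depending only on $n$, such that $H=m_nK_X$ is very ample. With
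this choice,
\begin{equation}\label{delta}
\delta(E)=\frac{\MY(X)}{m_n^2K_X^n}.
\end{equation}

\begin{lemma}\label{can}
The system of Hodge bundles $E$ is $\mu_H$-semistable, and $(X,H,E)$
is $(n+1)$-bounded.
\end{lemma}
\begin{proof}
The first assertion is Simpson's observation \cite{Si1}. The bundle
$\Omega_X$ is $\mu_H$-semistable, since $X$ has a K\"ahler-Einstein
metric. Let $G\subset E$ be a nonzero invariant subsheaf, whose
projection to $\Omega_X$ has rank $g$. Invariance forces
$G\cap\cO_X\neq0$. Thus $\rank G=g+1$, and
$$\frac{K_X^{n-1}c_1(G)}{\rank G}\leq\frac{g}{g+1}\cdot\frac{K_X^n}{n}
\leq\frac{K_X^n}{n+1}.$$
The second assertion holds because $H-K_X$ is nef, and $\Omega_X(2H)$
and $T_X(K_X+nH)\cong\Omega_X^{n-1}(nH)$ are globally generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Chern}]
The class $c_i(\Omega_X)=c_i(E)$ is a universal polynomial in $B$ and
the $\ch_k^B(E)$ with $k\geq2$, whose term involving only $B$ is
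$\binom{n+1}{i}B^i$. Hence $c_I(\Omega_X)-b_IK_X^n$ is a universal
linear combination of the numbers estimated in Theorem \ref{main1}.
That theorem applies by Lemma \ref{can}.
\end{proof}

\begin{theorem}\label{precise}
There is a constant $\kappa_n'$, depending only on $n$, with the
following property. Let $\gamma$ be a rational number such that
$$0<\gamma<\frac{1}{n+1}-\kappa_n'\Big(\frac{\MY(X)}{K_X^n}\Big)^{1/n}.$$
Let $\pi:\mathbb{P}(\Omega_X)\to X$ be the projection, and let $\xi$
be the tautological class. Then there is a proper Zariski closed
subset $Z\subset X$ such that:
\begin{enumerate}
\item If $g:Y\to X$ is a resolution of an $m$-dimensional subvariety
not contained in $Z$, where $m\geq1$, then $K_Y-(m+1)\gamma\,g^*K_X$
is pseudo-effective.
\item For every rational $\gamma'<\gamma$, the class
$\xi-\gamma'\pi^*K_X$ is big on every subvariety of
$\mathbb{P}(\Omega_X)$ not contained in $\pi^{-1}(Z)$.
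\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{main2}, Lemma \ref{can} and (\ref{delta}), for a
suitable $\kappa_n'$ there is a proper closed subset $Z$ such that
\begin{equation}\label{quot}
\deg Q\geq\gamma\rank Q\cdot\deg\nu^*K_X
\end{equation}
for every curve $\nu:C\to X$ not mapping into $Z$ and every Higgs
quotient bundle $Q$ of $\nu^*E$. We use the theorem of \cite{BDPP}: a
class on a smooth projective variety is pseudo-effective if it has
nonnegative degree on the general member of every covering family of
curves.

(1) Let $C$ be the normalization of a general member of a covering
family on $Y$, and let $\nu:C\to X$ be the induced map. The image $G$
of $\nu^*\Omega_X\to\Omega_Y|_C$ has rank $m$, so
$\deg G\leq K_Y\cdot C$. The kernel of this map is sent to zero in
$\Omega_C$, and is therefore killed by the Higgs field of $\nu^*E$.
Hence $G\oplus\cO_C$ is a Higgs quotient of rank $m+1$. By
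(\ref{quot}), $K_Y\cdot C\geq(m+1)\gamma\deg\nu^*K_X$.

(2) A curve in $\mathbb{P}(\Omega_X)$ which is not contracted by $\pi$
is given by a map $\nu:C\to X$ and a quotient line bundle of
$\nu^*\Omega_X$. With the zero Higgs field, this line bundle is a
Higgs quotient of $\nu^*E$. By (\ref{quot}), $\xi-\gamma\pi^*K_X$ has
nonnegative degree on every curve not contained in $\pi^{-1}(Z)$; for
contracted curves this is clear. So it is pseudo-effective on a
resolution of each subvariety not contained in $\pi^{-1}(Z)$. Finally,
$\xi-\gamma'\pi^*K_X$ is a combination with positive coefficients of
this class and the ample class $\xi+N\pi^*K_X$, for $N\gg0$.
\end{proof}

The constant $1/(n+1)$ cannot be raised: a totally geodesic
$m$-dimensional submanifold $Y$ of a ball quotient has
$K_Y\equiv\frac{m+1}{n+1}K_X|_Y$.

\begin{proof}[Proof of Theorem \ref{GGL}]
Take $\varepsilon_n=((n+1)\kappa_n')^{-n}$, and choose $\gamma>0$ and
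$Z$ as in Theorem \ref{precise}. Part (2) of that theorem, with
$\gamma'=0$, shows that $\Omega_X$ is big. Part (1) shows that every
subvariety not contained in $Z$ is of general type.

Let $f:\mathbb{C}\to X$ be a nonconstant holomorphic map whose image
is not contained in $Z$. Its derivative defines a lift
$f':\mathbb{C}\to\mathbb{P}(\Omega_X)$. By Theorem \ref{precise}(2), a
multiple of $\xi-\frac{\gamma}{2}\pi^*K_X$ has a nonzero section on
the Zariski closure of $f'(\mathbb{C})$. In terms of Nevanlinna's
characteristic functions, the First Main Theorem gives
$$\frac{\gamma}{2}\,T_f(R,K_X)\leq T_{f'}(R,\xi)+O(1).$$
McQuillan's tautological inequality \cite{McQ} (see also \cite{Voj})
states that
$$T_{f'}(R,\xi)\leq O\big(\log^+T_f(R,K_X)+\log R\big)$$
for $R$ outside a set of finite measure. Hence
$T_f(R,K_X)=O(\log R)$ outside such a set, and $f$ extends to a
morphism $\mathbb{P}^1\to X$. Its image is a rational curve not
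contained in $Z$, which contradicts the first paragraph.
\end{proof}

\begin{remark}\label{sharp}
Let $(X,D)$ be a smooth toroidal compactification of a noncompact ball
quotient, with $D$ a disjoint union of abelian varieties. Put
$L=K_X+D$ and $v=-(-D)^n>0$. The logarithmic Chern classes are
numerically trivial on $D$, and their Chern numbers are $b_IL^n$ by
\cite{Mum}. Since $c(T_X)=c(T_X(-\log D))(1+D)$, one finds
$K_X^n=L^n-v$, $\MY(X)=nv$, and
$$c_I(\Omega_X)-b_IK_X^n=\frac{b_I}{n}\MY(X)
\qquad\text{for }I\neq(1,\dots,1).$$
Along a tower of Galois covers, \'etale outside $D$, whose
ramification indices over $D$ tend to infinity, the canonical class
becomes ample and $v/L^n$ tends to zero. So the linear estimate in
Theorem \ref{Chern} has the optimal order as $\MY(X)/K_X^n\to0$. These
varieties contain abelian varieties, so the subset $Z$ in Theorem
\ref{GGL} is necessary, however small $\varepsilon_n$ is.
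\end{remark}

\end{document}
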